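# Transposition and Duflo's conjecture for compact isotropy groups

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

Let $G$ be an arbitrary real Lie group and $K_0$ a compact subgroup. Denote their complexified Lie algebras by $\mathfrak g$ and $\mathfrak k$, and the complexification of $K_0$ by $K$. The invariant differential operators on $G/K_0$ form the algebra

$$\mathcal D=\big(U(\mathfrak g)/U(\mathfrak g)\mathfrak k\big)^K. \tag{1.1}$$

Their principal symbols form the graded Poisson algebra

$$\mathcal P=\mathbb C[V]^K,\qquad V:=\mathfrak k^\perp\subseteq\mathfrak g^*,\qquad \{f,h\}(\xi)=\xi([df_\xi,dh_\xi]). \tag{1.2}$$

In 1986, Duflo [Du2] conjectured that, on any homogeneous space, the center $Z(\mathcal D)$ is isomorphic to the Poisson center $Z(\mathcal P)$. In general one has to twist by half-densities, but for compact $K_0$ this twist is trivial. We prove the conjecture for all compact $K_0$, hence for all homogeneous Riemannian manifolds. More precisely (Theorem 8.1), there is a canonical isomorphism of algebras

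$$Z(\mathcal P)\overset\sim\longrightarrow Z(\mathcal D):f\mapsto D_f \tag{1.3}$$

such that $D_f$ has principal symbol $f$ whenever $f$ is homogeneous. In particular, $\mathcal D\cong\mathcal P$ for every Gelfand pair (Corollary 8.2). The variant of the conjecture for nontrivial line bundles is not considered here.

Our construction involves a shift like the one in Knop's paper [Kn2]. On a multiplicity free space, the Harish-Chandra isomorphism involves a shift $\rho$ which is a sum of two half-traces. Theorem 2.2 of [Kn2] says that this shift turns transposition of differential operators into $z\mapsto-z$. Its proof combines the transposition of linear vector fields with Harish-Chandra's theorem on the center of an enveloping algebra.

Our shift can also be described by transposition. In section 3 we realize $\mathfrak g$, near a point $\xi$ of a coadjoint orbit, by operators which are symmetric under transposition. This requires a polarization. In section 4 we show that, for a natural class of polarizations, the kernel $I(\xi)$ does not depend on the choice. Cases B and C there resemble the two ingredients of Knop's proof. The symmetry also removes a constant term which would obstruct the existence of a $\mathfrak k$-fixed vector (section 5).

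The operator $D_f$ is then characterized by having eigenvalue $f(\xi)$ on this vector. It is constructed order by order. At each order one meets a rational function on $V$, and the main task is to show that it has no poles. This is done in sections 6 and 7 by degenerating the polarization. One type of divisor, caused by the action of $SU(2)$ on $S^3$, needs a separate argument.

Several cases of (1.3) are known. For $K_0=1$ it is Duflo's theorem [Du1], and for reductive $G$ it follows from Knop's Harish-Chandra homomorphism [Kn1]. The closest result is due to Rybnikov [Ry2]. He proved that certain *localizations* of the two centers are isomorphic, for a class of Riemannian spaces containing the Gelfand pairs. He proved the conjecture itself when $G=K_0\ltimes N$ with $N$ a Heisenberg group. As far as we know, it has remained open even for general Gelfand pairs. For background on these see [Vi], and for the conjecture on symmetric pairs see [CT].

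Twisted induction, reduction along ideals, and limits of polarizations are classical tools of the orbit method, see [Di] and [Du1]. Completed enveloping algebras are used as in [Lo]. The last section works out an example which shows both the shift and the exceptional divisor.

## 2. Generic covectors

The kernel of the action of $\mathfrak k$ on $\mathfrak g/\mathfrak k$ is an ideal of $\mathfrak g$. Dividing by it changes neither $\mathcal D$ nor $\mathcal P$, so we assume that it is zero.

Throughout, $F$ denotes an algebraically closed extension of $\mathbb C$. We extend scalars without change of notation. For $\xi\in\mathfrak g^*$, the form $\xi([x,y])$ on $\mathfrak g$ has kernel $\mathfrak g_\xi$. Orthogonal complements inside $\mathfrak g$ refer to this form. A *polarization* is a subalgebra which is a maximal isotropic subspace.

The $K$-module $V$ is the complexification of a real $K_0$-module. Hence the general fiber of $\pi:V\to V/\!\!/K=\operatorname{Spec}\mathcal P$ is a single closed orbit, and $\mathbb C(V)^K$ is the quotient field of $\mathcal P$ ([Sch] §5). Let $r$ be the dimension of this orbit. We call $\xi\in V(F)$ *generic* if its coordinates are algebraically independent over $\mathbb C$.

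**Definition:** A Lie algebra $\mathfrak g$ over $F$ together with $\xi\in\mathfrak g^*$ is *tame* if

- $\mathfrak g_\xi=\mathfrak s\oplus\mathfrak a$, where $\mathfrak s$ is semisimple and $\mathfrak a$ is the center of $\mathfrak g_\xi$, and
- every simple $\mathfrak s$-module of symplectic type has even multiplicity in $\mathfrak g$.

**2.1. Lemma.** *Let $\xi\in V(F)$ be generic and put $\Theta:=\mathfrak g\xi\cap V$.*

*a) The algebra $\mathfrak k_\xi$ acts semisimply on $\mathfrak g$, with trace zero on $\mathfrak k/\mathfrak k_\xi$, and trivially on $V/\mathfrak k\xi$.*

*b) The pair $(\mathfrak g,\xi)$ is tame, with $\mathfrak s=[\mathfrak k_\xi,\mathfrak k_\xi]$.*

*c) If $f\in Z(\mathcal P)$ then $df_\xi$ vanishes on $\Theta$.*

*Proof:* a) The orbit $K\xi$ is closed, so $K_\xi$ is reductive. This gives the first two assertions. The dual of $V/\mathfrak k\xi$ is spanned by the $K_\xi$-fixed vectors $dh_\xi$, $h\in\mathcal P$.

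b) The rank of the form $\xi([x,y])$ is maximal on $V$. Differentiating in a direction $\eta\in V$ gives $\eta([\mathfrak g_\xi,\mathfrak g_\xi])=0$. Thus $[\mathfrak g_\xi,\mathfrak g_\xi]\subseteq\mathfrak k_\xi$. Consequently, a $\mathfrak k_\xi$-stable complement of $\mathfrak k_\xi$ in $\mathfrak g_\xi$ commutes with $\mathfrak k_\xi$. Let $\mathfrak a$ be its sum with the center of $\mathfrak k_\xi$. Then $[\mathfrak a,\mathfrak a]$ lies in that center, so it acts semisimply on $\mathfrak g$. By Lie's theorem it also acts nilpotently. Hence it is zero. The parity condition holds because $\mathfrak g$ has a nondegenerate $K$-invariant symmetric form.

c) We have $x\xi\in V$ if and only if $x$ annihilates $\mathfrak k\xi$. Modulo $\mathfrak k$, such an $x$ is a combination of vectors $dh_\xi$, $h\in\mathcal P$. Now use $\{f,h\}=0$ and the invariance of $f$. ∎

## 3. Polarizations and transposition

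In this section, $R\supseteq\mathbb C$ is a field or a valuation ring. A bar denotes reduction to its residue field. Let $\mathfrak g$ be a Lie algebra which is a free $R$-module of finite rank, and let $\xi\in\mathfrak g^*$. Put

$$U_\hbar:=T(\mathfrak g)[\hbar]\,/\,(xy-yx-\hbar[x,y]). \tag{3.1}$$

Give the elements $x-\xi(x)$ order $1$ and give $\hbar$ order $2$. Let $\widehat U=\widehat U(\mathfrak g)$ be the corresponding completion. It consists of formal series in ordered monomials. Similarly, let

$$\mathcal W=R[[q_1,\dots,q_d,y_1,\dots,y_d,\hbar]],\qquad y_i=\hbar\,\partial/\partial q_i,$$

be the formal Weyl algebra, where $q_i$ and $y_i$ have order $1$. Their span $T$ is a symplectic $R$-module. Ideals and submodules of complete objects are always understood to be closed.

Let $Q\in S^2T\subseteq\mathcal W$ be a symmetrized quadratic element. It acts on $T$ by $\hbar^{-1}[Q,\cdot\,]$. If it preserves a Lagrangian subspace $L$, then

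$$Q\equiv\tfrac\hbar2\operatorname{tr}_{T/L}Q\pmod{\mathcal WL},\qquad Q\equiv-\tfrac\hbar2\operatorname{tr}_{T/L}Q\pmod{L\mathcal W}. \tag{3.2}$$

This follows from $\frac12(yq+qy)=qy+\frac\hbar2=yq-\frac\hbar2$. It is the computation behind the summand $\chi/2$ of $\rho$ in [Kn2] §2.

Now let $\mathfrak p\subseteq\mathfrak g$ be a subalgebra and a direct summand of corank $d$, with $\xi([\mathfrak p,\mathfrak p])=0$. We recall the formal homogeneous space attached to it, see [Bl]. By the Poincaré–Birkhoff–Witt theorem, the coinduced module $\operatorname{Hom}_{U(\mathfrak p)}(U(\mathfrak g),R)$ is an algebra $R[[q_1,\dots,q_d]]$. Each $x\in\mathfrak g$ acts on it by a vector field $X_x$ with $X_x(0)=x\bmod\mathfrak p$.

The module coinduced from the character $\xi|_{\mathfrak p}$ is free of rank one over $R[[q]]$. Choose a generator $\sigma$ with $\sigma(1)=1$ and $\sigma|_{\mathfrak g}=\xi$. Then $x$ acts by $X_x+\varphi_x$, where $x\sigma=\varphi_x\sigma$ and $\varphi_x(0)=\xi(x)$.

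Transposition is the antiautomorphism with ${}^tq_i=q_i$ and ${}^t(\partial/\partial q_i)=-\partial/\partial q_i$. Define

$$\Phi(x):=\tfrac\hbar2\,(X_x-{}^tX_x)+\varphi_x=\hbar\big(X_x+\tfrac12\operatorname{div}X_x\big)+\varphi_x. \tag{3.3}$$

These operators are fixed by transposition combined with $\hbar\mapsto-\hbar$. Since $\varphi$ and $\operatorname{div}X$ are cocycles, we obtain a homomorphism $\Phi:\widehat U\to\mathcal W$. Write

$$\Phi(x)=\xi(x)+\ell(x)+(\text{terms of order}\ge2),\qquad\ell(x)\in T.$$

For $x\in\mathfrak p$, the commutation relations evaluated at $q=0$ give

$$\operatorname{div}X_x(0)=-\operatorname{tr}_{\mathfrak g/\mathfrak p}x,\qquad (X_{x'}\varphi_x)(0)=\xi([x',x]). \tag{3.4}$$

The $y$-part of $\ell(x)$ is $x\bmod\mathfrak p$ and the $q$-part is $d\varphi_x(0)$. Hence

$$\ker\bar\ell=\bar{\mathfrak p}\cap\mathfrak g_{\bar\xi}. \tag{3.5}$$

Put $\delta:=\frac12\operatorname{tr}_{\mathfrak g/\mathfrak p}$ and

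$$M(\mathfrak p):=\widehat U\Big/\sum_{x\in\mathfrak p}\widehat U\big(x-\xi(x)-\hbar\delta(x)\big).$$

**3.1. Lemma.** *Let $R=F$ and let $\mathfrak p$ be a polarization. Then $\Phi$ is surjective, and its kernel $I(\mathfrak p)$ is the annihilator of $M(\mathfrak p)$. The image $J$ of $I(\mathfrak p)$ in $\widehat S:=\widehat U/\hbar\widehat U$ is the largest proper Poisson ideal. In particular, $J$ does not depend on $\mathfrak p$.*

*Proof:* By (3.5), $\ell$ identifies $\mathfrak g/\mathfrak g_\xi$ with $T$. So $\Phi$ is surjective and $\widehat S/J=F[[q,y]]$. This ring has no nonzero proper Poisson ideal, which proves the assertion on $J$. For the same reason, $\mathcal W$ acts faithfully on every nonzero separated module without $\hbar$-torsion.

Consider the module $\mathcal W/\sum_i\mathcal Wq_i$. By (3.4), $\mathfrak p$ acts on its generator by $\xi+\hbar\delta$. So it is a quotient of $M(\mathfrak p)$. Both modules are free of $\hbar$-torsion, and modulo $\hbar$ both are power series rings in $d$ variables. Hence they are isomorphic. ∎

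## 4. The canonical ideal

Let $(\mathfrak g,\xi)$ be tame over $F$. We define *admissible* polarizations by induction on $\dim\mathfrak g$.

Let $\mathfrak n$ be the largest nilpotent ideal of $\mathfrak g$, so that $\mathfrak g/\mathfrak n$ is reductive. Let $\mathfrak z$ be the center of $\mathfrak n$ and $\mathfrak n_2/\mathfrak z$ the center of $\mathfrak n/\mathfrak z$. The center $\mathfrak i$ of $\mathfrak n_2$ is an abelian ideal of $\mathfrak g$. Put $\mathfrak j:=\mathfrak i\cap\ker\xi$.

**Case A:** $\mathfrak i^\perp\ne\mathfrak g$ or $\mathfrak j\ne0$. Put $\mathfrak g':=\mathfrak i^\perp/\mathfrak j$, with the induced covector. Its stabilizer is $(\mathfrak g_\xi+\mathfrak i)/\mathfrak j$, and $\mathfrak i/\mathfrak j$ is central in $\mathfrak g'$. We have $\mathfrak g/\mathfrak i^\perp\cong(\mathfrak i/\mathfrak i\cap\mathfrak g_\xi)^*$ and $\mathfrak i\cap\mathfrak g_\xi\subseteq\mathfrak a$. So, up to trivial $\mathfrak s$-modules, $\mathfrak g\cong\mathfrak g'\oplus\mathfrak i\oplus\mathfrak i^*$. Thus $\mathfrak g'$ is tame. The admissible polarizations of $\mathfrak g$ are the preimages of those of $\mathfrak g'$.

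Outside of Case A, the ideal $\mathfrak i=\mathfrak z$ is central in $\mathfrak g$, and $\xi$ is injective on it. The bracket is then nondegenerate on $\mathfrak n_2/\mathfrak z$. So $\mathfrak n=\mathfrak n_2+\mathfrak c$, where $\mathfrak c$ is the centralizer of $\mathfrak n_2$ in $\mathfrak n$. The ideal $\mathfrak c/\mathfrak z$ meets the center of $\mathfrak n/\mathfrak z$ trivially and is therefore zero. Thus $\mathfrak n=\mathfrak v\oplus\mathfrak z$, where $\mathfrak v:=\mathfrak n\cap\ker\xi$ is symplectic and $[\mathfrak v,\mathfrak v]\subseteq\mathfrak z$.

**Case B:** $\mathfrak v\ne0$. Put $\mathfrak g':=\mathfrak n^\perp$. Then $\mathfrak g=\mathfrak g'\oplus\mathfrak v$ is an orthogonal sum, and $\mathfrak g'$ normalizes $\mathfrak v$. Since $\mathfrak g'/\mathfrak z\cong\mathfrak g/\mathfrak n$ is reductive, $\mathfrak g'$ is an orthogonal $\mathfrak s$-module. Hence $\mathfrak g'$ is tame, and the parity condition also holds for $\mathfrak v$. The admissible polarizations are the sums $\mathfrak p'\oplus L$, where $\mathfrak p'\subseteq\mathfrak g'$ is admissible and $L\subseteq\mathfrak v$ is a $\mathfrak p'$-stable Lagrangian subspace.

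**Case C:** $\mathfrak v=0$. Then $\mathfrak g$ is reductive. Identify $\xi$ with an element $\xi_s+\xi_n$ of $\mathfrak g$ (Jordan decomposition), and let $\mathfrak l$ be the centralizer of $\xi_s$.

We claim that the component $e$ of $\xi_n$ in a simple factor $\mathfrak l_1$ of $\mathfrak l$ is zero or regular. Suppose $e\neq0$. An $sl_2$-triple through $e$ grades the centralizer $\mathfrak l_1^e=\mathfrak c_0\oplus\mathfrak c_{>0}$. By tameness, the nilpotent ideal $\mathfrak c_{>0}$ is central in $\mathfrak l_1^e$. So $\mathfrak c_0$ commutes with the $sl_2$-module generated by $\mathfrak c_{>0}$, which is a complement of $\mathfrak c_0$ in $\mathfrak l_1$. Thus $\mathfrak c_0$ is a proper ideal of $\mathfrak l_1$, hence zero. So $\mathfrak l_1^e$ is abelian. An element with abelian centralizer is regular [Ku], which proves the claim.

Let $\mathfrak p_{\mathfrak l}$ be the sum of the center of $\mathfrak l$, the factors with $e=0$ (these form $\mathfrak s$), and the Borel subalgebras containing $e$ in the other factors. The admissible polarizations are the sums $\mathfrak p_{\mathfrak l}\oplus\mathfrak u$, where $\mathfrak l\oplus\mathfrak u$ is a parabolic subalgebra with nilradical $\mathfrak u$.

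**4.1. Lemma.** *Admissible polarizations exist. Each has $\mathfrak s$ as a Levi subalgebra.*

*Proof:* Everything follows by induction, except the existence of $L$ in Case B. Let $L$ be a maximal $\mathfrak p'$-stable isotropic subspace of $\mathfrak v$. Then $L^\perp/L$, formed in $\mathfrak v$, has no nonzero isotropic submodule. So it is an orthogonal sum of pairwise nonisomorphic simple symplectic modules. On each of them the radical of $\mathfrak p'$ acts by a character, which vanishes by self-duality. Hence they are distinct simple $\mathfrak s$-modules of symplectic type. Each of them has odd multiplicity in $\mathfrak v$. Therefore $L^\perp=L$. ∎

**4.2. Theorem.** *The ideal $I(\mathfrak p)$ is the same for all admissible $\mathfrak p$.*

*Proof:* *Case A.* The algebra $\widehat U$ is a topologically free right $\widehat U(\mathfrak i^\perp)$-module. The module $M(\mathfrak p)$ is induced from $M(\mathfrak p/\mathfrak j)$, twisted by the character $\frac\hbar2\operatorname{tr}_{\mathfrak g/\mathfrak i^\perp}$ of $\mathfrak i^\perp$. By induction, the annihilator $I'\subseteq\widehat U(\mathfrak i^\perp)$ of this twisted module does not depend on $\mathfrak p$. By freeness, $I(\mathfrak p)$ is the largest two-sided ideal contained in $\widehat UI'$.

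*Case B.* Divide by $z-\xi(z)$, $z\in\mathfrak z$. Then $\mathfrak v$ generates a formal Weyl algebra $\mathcal W(\mathfrak v)$. For $x\in\mathfrak g'$ let $Q(x)\in S^2\mathfrak v$ be the element acting on $\mathfrak v$ like $x$. The assignment $x\mapsto Q(x)\otimes1+1\otimes x$ gives

$$\widehat U(\mathfrak g)/(z-\xi(z))\cong\mathcal W(\mathfrak v)\,\widehat\otimes\,\widehat U(\mathfrak g')/(z-\xi(z)).$$

We have $\operatorname{tr}_{\mathfrak g/\mathfrak p}=\operatorname{tr}_{\mathfrak v/L}+\operatorname{tr}_{\mathfrak g'/\mathfrak p'}$ on $\mathfrak p'$. So (3.2) yields

$$M(\mathfrak p)\cong\big(\mathcal W(\mathfrak v)/\mathcal W(\mathfrak v)L\big)\,\widehat\otimes\,M(\mathfrak p').$$

The Weyl algebra $\mathcal W(\mathfrak v)\widehat\otimes\,\widehat U(\mathfrak g')/I(\mathfrak p')$ acts faithfully on this module. So the annihilator is determined by $I(\mathfrak p')$, and we conclude by induction.

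*Case C.* Fix a Cartan subalgebra in $\mathfrak p_{\mathfrak l}$ and positive roots for $\mathfrak s$. The module $M(\mathfrak p)$ is a completed highest weight module. By Harish-Chandra's theorem its infinitesimal character is $\xi_s+\hbar\rho_{\mathfrak s}$, which does not depend on $\mathfrak u$. Thus, if $I$ and $I'$ belong to two admissible polarizations, then $P-P(\xi)$ lifts to $I\cap I'$ for every invariant polynomial $P$.

The differentials $dP_\xi$ span $\mathfrak a$. Indeed, by Chevalley's theorem the map between the adjoint quotients of $\mathfrak l$ and $\mathfrak g$ is étale at the image of $\xi$. So we may use the invariants of $\mathfrak l$. At a regular element of a simple factor their differentials span the centralizer [Ko].

Now suppose $I+\hbar^m\widehat U=I'+\hbar^m\widehat U$. This holds for $m=1$ by Lemma 3.1. Write $u\in I$ as $u'+\hbar^mw$ with $u'\in I'$. The quotients by $I$ and $I'$ have no $\hbar$-torsion. Therefore $u\mapsto w$ induces a well defined map

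$$\psi:J\to\widehat S/J,$$

which is $\widehat S$-linear and $\mathfrak g$-equivariant. Its value at $\xi$ is a $\mathfrak g_\xi$-invariant linear form on the conormal space $\mathfrak g_\xi$ of $J$. This form kills $\mathfrak s$ by invariance, and it kills $\mathfrak a$ by the two preceding paragraphs. So $\psi(J)$ is a proper Poisson ideal of $\widehat S/J$, hence zero. By symmetry, $I$ and $I'$ agree modulo $\hbar^{m+1}$. Thus $I=I'$. ∎

We denote this ideal by $I(\xi)$. The class of admissible polarizations was defined without choices. Hence $I(\xi)$ is *natural*: it is compatible with isomorphisms of pairs $(\mathfrak g,\xi)$ and with field extensions. Moreover, for $c\in\mathbb C^*$ the substitution $x\mapsto cx$, $\hbar\mapsto c\hbar$ carries $I(c\xi)$ to $I(\xi)$.

From now on, $\mathfrak g$ is again the complex Lie algebra of section 2. Every $\mathbb C$-derivation $\partial$ of $F$ acts on $U_\hbar\otimes_{\mathbb C}F$ through the second factor. It lowers the order by at most one, so it extends to $\widehat U$.

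**4.3. Corollary.** *If $(\mathfrak g,\xi)$ is tame and $\partial\xi\in\mathfrak g\xi$, then $\partial I(\xi)\subseteq I(\xi)$.*

*Proof:* Write $\partial\xi=x\xi$ and consider the embedding $\iota=\exp(t\partial):F\to F[[t]]$. Let $\Gamma$ be the automorphism of $\mathfrak g\otimes F[[t]]$ with $d\Gamma/dt=\operatorname{ad}(\iota x)\Gamma$ and $\Gamma(0)=1$. Then $\iota\xi=\Gamma\xi$, since both sides solve the same initial value problem.

By naturality, $\Gamma^{-1}\iota$ maps $I(\xi)$ into the ideal $I(\xi)$ formed over an algebraic closure of $F((t))$. Thus $\Phi(\Gamma^{-1}\iota u)=0$ for $u\in I(\xi)$. Since $\Phi$ is defined over $F$, the coefficient of $t$ gives $(\partial-\operatorname{ad}x)u\in I(\xi)$. Finally, $\operatorname{ad}x=\hbar^{-1}[x,\cdot\,]$ preserves $I(\xi)$. ∎

## 5. The spherical module

Let $\xi\in V(F)$ be generic. Define

$$N_\xi:=\widehat U/\big(I(\xi)+\widehat U\mathfrak k\big)=\mathcal W/\mathcal W\Phi(\mathfrak k),\qquad O_\xi:=N_\xi/\hbar N_\xi. \tag{5.1}$$

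The local ring $O_\xi$ is a quotient of the completed local ring of $V$ at $\xi$. Its tangent space is $\Theta$, and its cotangent space is $T/\ell(\mathfrak k)$.

Let $\mathfrak d$ be the set of $\mathbb C$-derivations $\partial$ of $F$ with $\partial\xi\in\Theta$. Since $\xi$ is generic, every vector of $\Theta$ arises in this way. By Corollary 4.3, $\mathfrak d$ acts on $N_\xi$ and on $O_\xi$. It kills the images of all elements of $U_\hbar$ which are defined over $\mathbb C$.

**5.1. Proposition.**

*a) $O_\xi$ is a formal power series ring over $F$.*

*b) An element of $O_\xi$ which is killed by $\mathfrak d$ and vanishes at $\xi$ is zero.*

*c) $N_\xi$ has no $\hbar$-torsion.*

*Proof:* We have $\partial(x-\xi(x))=-(\partial\xi)(x)$ for $x$ defined over $\mathbb C$. So $\partial\in\mathfrak d$ acts on $\operatorname{gr}O_\xi$ as the derivative in the direction $-\partial\xi$. The kernel of $S(\Theta^*)\to\operatorname{gr}O_\xi$ is therefore stable under all directional derivatives. Hence it is zero, which proves a). Looking at lowest order terms, we get b). In the same way we see that a nonzero $\mathfrak d$-stable ideal of $O_\xi$ contains a unit.

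The kernel of $\hbar^j:O_\xi\to\hbar^jN_\xi/\hbar^{j+1}N_\xi$ is a $\mathfrak d$-stable ideal. If all these kernels vanish, we have c). Otherwise $\hbar^jN_\xi=\hbar^{j+1}N_\xi$ for some $j$, and so $\hbar^j\in\mathcal W\Phi(\mathfrak k)$. We show that this is impossible.

The algebra $\mathfrak k_\xi$ lies in $\mathfrak p\cap\ker\xi$ and acts semisimply on $\mathfrak g$. Hence, in section 3, we may choose the coordinates $q$ to span a $\mathfrak k_\xi$-module, and $\sigma$ to be $\mathfrak k_\xi$-fixed. For $x\in\mathfrak k_\xi$, the field $X_x$ is then linear and $\varphi_x=0$. By (3.3),

$$\Phi(x)\in S^2T\qquad\text{for all }x\in\mathfrak k_\xi. \tag{5.2}$$

The absence of a constant term is what the symmetry under transposition provides.

The subspace $E:=\ell(\mathfrak k)\cong\mathfrak k/\mathfrak k_\xi$ of $T$ is isotropic. Choose a $\mathfrak k_\xi$-stable decomposition $T=E\oplus E'\oplus T_0$, with $E'$ isotropic and dual to $E$, and with $T_0$ orthogonal to both. By Lemma 2.1a, $\mathfrak k_\xi$ acts trivially on $T_0\cong\Theta/\mathfrak k\xi$ and with trace zero on $E$. Write $T_0=L_0\oplus L_1$ as a sum of Lagrangian subspaces. Put $L:=E'\oplus L_0$, and let $B\subseteq\mathcal W$ be the commutative algebra of series in $L_1$ and $\hbar$.

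Let $v$ be the generator of the right module $\mathcal W/L\mathcal W$. By (5.2), $\Phi(\mathfrak k_\xi)$ commutes with $B$. By (3.2), it kills $v$. Hence it kills $vB$.

Let $x_1,\dots,x_r$ span a complement of $\mathfrak k_\xi$ in $\mathfrak k$. Every element of $\mathcal W/L\mathcal W$ has a unique expansion

$$\sum_\alpha v\,b_\alpha\,\Phi(x_1)^{\alpha_1}\cdots\Phi(x_r)^{\alpha_r},\qquad b_\alpha\in B.$$

Apply the Poincaré–Birkhoff–Witt theorem to $\mathfrak k$, with $\mathfrak k_\xi$ ordered first. It shows that $b_0=0$ for all elements of $v\mathcal W\Phi(\mathfrak k)$. But $v\hbar^j$ has $b_0=\hbar^j$. ∎

## 6. Degeneration of polarizations

Let $\mathcal D_\hbar:=(U_\hbar/U_\hbar\mathfrak k)^K$, formed over $\mathbb C$ and graded by $\deg x=\deg\hbar=1$. Since $K$ is reductive, $\mathcal D_\hbar$ is a quotient of $U_\hbar^K$, and

$$\mathcal D_\hbar/(\hbar)=\mathcal P,\qquad\mathcal D_\hbar/(\hbar-1)=\mathcal D.$$

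We write $[D]$ for the image of $D\in\mathcal D_\hbar$ in $N_\xi$.

In this section and the next, we fix $m\geq1$ and homogeneous elements $f\in Z(\mathcal P)$ and $D\in\mathcal D_\hbar$ of the same degree $n$. We assume

$$[D]-f(\xi)\in\hbar^mN_\xi\qquad\text{for all generic }\xi. \tag{6.1}$$

Dividing by $\hbar^m$ and reducing modulo $\hbar$ gives an element $\beta_\xi\in O_\xi$. Let $b(\xi)\in F$ be its value at $\xi$.

Take for $F$ an algebraic closure of $\mathbb C(V)$, with its tautological point $\xi$. By naturality, $b(\xi)$ is fixed by the Galois group. So it is a rational function $b$ on $V$. Again by naturality, this function gives the value $b(\xi)$ at every generic point, and

$$b\in\mathbb C(V)^K\text{ is homogeneous of degree }n-m. \tag{6.2}$$

Let $R\supseteq\mathbb C$ be a valuation ring of $F$ and $\mathfrak p\subseteq\mathfrak g\otimes F$ a subalgebra. Then $\mathfrak p\cap(\mathfrak g\otimes R)$ is a direct summand. Its reduction $\bar{\mathfrak p}$ is a subalgebra of the same dimension.

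**6.1. Lemma.** *Let $\xi\in V(R)$ be generic and let $\mathfrak p$ be an admissible polarization at $\xi$. Assume*

$$\dim(\mathfrak k_{\bar\xi}\cap\bar{\mathfrak p})\le\dim\mathfrak k-r. \tag{6.3}$$

*Then $b(\xi)\in R$.*

*Proof:* Carry out the construction of section 3 over $R$. This gives $\Phi:U_\hbar\to\mathcal W_R\subseteq\mathcal W_F$. By (3.5) and (6.3), there are $x_1,\dots,x_r\in\mathfrak k$ such that the $\ell(x_i)$ are part of an $R$-basis of $T$. Let $w_1,\dots,w_{2d-r}$ be the rest of this basis. The ordered monomials

$$\hbar^j\,w^\alpha\,\Phi(x_1)^{\gamma_1}\cdots\Phi(x_r)^{\gamma_r}$$

form a topological $R$-basis of $\mathcal W_R$, as one sees from their lowest order terms. Hence $[D]-f(\xi)$ is a series in the monomials $\hbar^jw^\alpha$ with coefficients in $R$.

Over $F$, the $w_i$ project to a basis of $T/\ell(\mathfrak k)$. By Proposition 5.1, the monomials $\hbar^jw^\alpha$ are therefore a topological $F$-basis of $N_\xi$. In this basis, $b(\xi)$ is the coefficient of $\hbar^m$. ∎

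**Remark:** The limit $\bar{\mathfrak p}$ need not be a polarization at $\bar\xi$. So the lemma applies even where the coadjoint orbits drop in dimension.

## 7. Absence of poles

**7.1. Theorem.** *The function $b$ belongs to $\mathcal P$.*

We first prove a lemma on $SL_2$. Let $\kappa\supseteq\mathbb C$ be algebraically closed and let $F=\kappa((\varepsilon^{\mathbb R}))$ be the field of Hahn series, with valuation $\nu$ and valuation ring $R$. This field is algebraically closed and spherically complete: every chain of discs has nonempty intersection.

Let $e,h,e_-$ be the standard basis of $sl_2$, with $e$ upper triangular. For $c\in R$ and $0\le\theta\le1$ put

$$g(c,\theta):=\begin{pmatrix}\varepsilon^{-\theta}&0\\0&\varepsilon^{\theta}\end{pmatrix}\begin{pmatrix}1&c\\0&1\end{pmatrix}.$$

Suppose given a nontrivial homomorphism $SL_2\to K$ and a subalgebra $\mathfrak p\subseteq\mathfrak g\otimes F$. Let $\mathfrak p(c,\theta)$ be the reduction of $g(c,\theta)\mathfrak p$.

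**7.2. Lemma.** *Assume that no $\mathfrak p(c,\theta)$ contains $sl_2$, and that $e\notin\mathfrak p(0,0)$. Then there is a pair $(c,\theta)$ such that either $\mathfrak p(c,\theta)\cap sl_2=0$, or $\theta=1$ and $e\notin\mathfrak p(c,1)$.*

*Proof:* Call $(c,\theta)$ *good* if $e\notin\mathfrak p(c,\theta)$. We have

$$g(c+\gamma\varepsilon^{2\theta},\theta)=\exp(\gamma e)\,g(c,\theta). \tag{7.1}$$

So goodness depends only on the disc $c+\varepsilon^{2\theta}R$. If $\Pi$ is a Plücker vector of $g(c,\theta)\mathfrak p$, then goodness means $\nu(e\wedge\Pi)=\nu(\Pi)$. For fixed $c$, this is a closed condition on $\theta$. By spherical completeness and Zorn's lemma there is a minimal good disc, given by some $(c,\theta)$.

Suppose that $\theta<1$ and that $\mathfrak u:=\mathfrak p(c,\theta)\cap sl_2$ is nonzero. Choose $0\ne x\in\mathfrak u$, nilpotent if possible. Since $x$ is not a multiple of $e$, it has an eigenline other than the first coordinate axis. Using (7.1), we change $c$ within its disc so that $x$ becomes lower triangular.

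For small $\eta>0$, the subalgebra $\mathfrak p':=\mathfrak p(c,\theta+\eta)$ is spanned by the components of highest $h$-weight of the vectors in $\mathfrak p(c,\theta)$. There are two cases.

- If $x$ is nilpotent, then $e_-\in\mathfrak p'$. Since $sl_2\not\subseteq\mathfrak p'$, we get $e\notin\mathfrak p'$.
- Otherwise, a lower unipotent matrix $u$ conjugates $x$ to a multiple of $h$. The subalgebra $u\,\mathfrak p(c,\theta)$ contains $h$ and is therefore graded. Since $u$ does not change highest components, $\mathfrak p'=u\,\mathfrak p(c,\theta)$. By the choice of $x$, the algebra $\mathfrak u$ has no nonzero nilpotent element. So again $e\notin\mathfrak p'$.

In both cases $(c,\theta+\eta)$ is good, contradicting minimality. ∎

*Proof of Theorem 7.1:* The ring $\mathcal P$ is normal. So suppose that $b$ has a pole along a prime divisor $\Delta\subset V/\!\!/K$.

*Step 1: the general fiber of $\pi$ over $\Delta$ contains no orbit of dimension $r$.* Otherwise there is a component $Y$ of $\pi^{-1}(\Delta)$ which dominates $\Delta$ and whose general point has an orbit of dimension $r$. It is a prime divisor of $V$, and $b$ has a pole along it. Extend its valuation to an algebraic closure of $\mathbb C(V)$. Then (6.3) holds for every $\mathfrak p$, contradicting Lemma 6.1.

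*Step 2: the slice.* Let $K\xi_0$ be the closed orbit over a general point of $\Delta$, and put $H:=K_{\xi_0}$. Let $S=S^H\oplus Z$ be an $H$-stable complement of $\mathfrak k\xi_0$ in $V$. By Luna's slice theorem [Lu]:

- the map $(\xi_0+S)/\!\!/H\to V/\!\!/K$ is étale at $\xi_0$;
- the isotropy stratum of $\pi(\xi_0)$ corresponds locally to $\xi_0+S^H$;
- the fiber of $\pi$ through $\xi_0$ is $K\times_H\mathcal N$, where $\mathcal N$ is the null cone of $Z$.

Moreover, $(H,Z)$ is the complexification of an orthogonal representation of a compact group ([Sch] §5).

The stratum has codimension at most one, and $Z\ne0$ by Step 1. So $\dim Z/\!\!/H=1$. Thus the compact group is transitive on the unit sphere, $\mathbb C[Z]^H$ is generated by a quadratic form $t$, and $\Delta$ pulls back locally to $t=0$. We have $r=\dim K/H+\dim Z-1$. So Step 1 says that $H$ has no open orbit in $\mathcal N=\{t=0\}$. In particular $\dim Z>1$.

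The connected compact linear groups transitive on spheres are ([MS], [Bo])

$$SO(n),\ U(n),\ SU(n),\ Sp(n),\ Sp(n)U(1),\ Sp(n)Sp(1),\ G_2,\ Spin(7),\ Spin(9).$$

By linear algebra and Witt's theorem, the complexified group has an open orbit in $\mathcal N$ for $SO(n)$, $U(n)$, $SU(n)$ with $n\ge3$, and $Sp(n)$ with $n\ge2$. The same then holds for their overgroups, including $Spin(7)\supset SU(4)$. The complex group $G_2$ is transitive on $\mathcal N\setminus\{0\}$, and $Spin(9,\mathbb C)$ has an orbit of dimension $15$ in $\mathcal N$, see [Ig].

Only $SU(2)=Sp(1)$ remains. Thus $\mathfrak h=\mathfrak k_*\oplus sl_2$, where $\mathfrak k_*$ acts trivially on $S$. The space $Z$ consists of the $2\times2$ matrices, $SL_2$ acts by left multiplication, and $t=\det$.

*Step 3: a degeneration inside the slice.* Let $\kappa$ be an algebraic closure of the function field of $\xi_0+S^H$, with tautological point $\xi_1$. Let $F=\kappa((\varepsilon^{\mathbb R}))$ and put

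$$\xi:=\xi_1+\varepsilon w,\qquad w\in SL_2(\mathbb C)\subset Z.$$

Then $t=\varepsilon^2$. Hence $\xi$ lies over the generic point of $V/\!\!/K$, and $\nu(b(\xi))<0$.

The point $\xi$ need not be generic in $V$, but this is harmless. Enlarge $\kappa$ to an algebraic closure of the function field $\kappa(K^0)$, and let $k$ be the tautological point of $K^0$. Since the general fiber of $\pi$ is one orbit, $k\xi'$ is generic for every $\xi'\in K(F)\xi$. Translation by $k$ affects neither $b$, nor tameness, nor condition (6.3). So $(\mathfrak g,\xi)$ is tame, and Lemma 6.1 applies to all integral points of $K(F)\xi$.

Consider the points $\eta\in\xi_0+S$ for which the map $\mathfrak k/\mathfrak h\to V/S$, $x\mapsto x\eta$, is injective. At these points $\mathfrak k_\eta\subseteq\mathfrak h$. They form an open $H$-stable set containing $\xi_0$. This set therefore contains $\xi_1$, the point $\xi$, and all of $\xi_1+\mathcal N$. In particular $\mathfrak k_\xi=\mathfrak k_*$. So $\mathfrak s=[\mathfrak k_*,\mathfrak k_*]$ is defined over $\mathbb C$ and is fixed by $SL_2$.

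Let $\mathfrak p$ be an admissible polarization at $\xi$, and let $g\in SL_2(F)$. By Lemma 4.1, $g\mathfrak p=\mathfrak s\oplus\mathfrak r$ with a solvable ideal $\mathfrak r$. The reduction $\bar{\mathfrak r}$ is a solvable ideal of $\overline{g\mathfrak p}$, so it meets $\mathfrak s$ trivially. Counting dimensions gives $\overline{g\mathfrak p}=\mathfrak s\oplus\bar{\mathfrak r}$. This algebra cannot contain the semisimple algebra $\mathfrak s\oplus sl_2$. Hence

$$sl_2\not\subseteq\overline{g\mathfrak p}\qquad\text{for all }g\in SL_2(F).$$

After translating $(\xi,\mathfrak p)$ by an element of $SL_2(\mathbb C)$, we may therefore assume $e\notin\bar{\mathfrak p}$.

Choose $(c,\theta)$ as in Lemma 7.2 and put $\xi':=g(c,\theta)\xi$. This point is integral. There are two cases.

- If $\theta<1$, its reduction is $\xi_1$, with stabilizer $\mathfrak k_*\oplus sl_2$.
- If $\theta=1$, its reduction is $\xi_1$ plus a nonzero matrix with zero second row. The stabilizer is $\mathfrak k_*\oplus\kappa e$.

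In both cases the stabilizer meets $\mathfrak p(c,\theta)$ in $\mathfrak k_*$, which has dimension $\dim\mathfrak k-r$. Lemma 6.1 gives $b(\xi')\in R$. This contradicts $b(\xi')=b(\xi)$. ∎

## 8. The isomorphism

**8.1. Theorem.** *There is an isomorphism of algebras $Z(\mathcal P)\to Z(\mathcal D)$, $f\mapsto D_f$, such that $D_f$ has principal symbol $f$ whenever $f$ is homogeneous. It commutes with all automorphisms of the pair $(\mathfrak g,K)$.*

*Proof:* Let $\xi$ be generic. The map $\mathcal P\to O_\xi$ is injective and $N_\xi$ has no $\hbar$-torsion. So $D\mapsto[D]$ is injective on $\mathcal D_\hbar$.

The algebra $Z(\mathcal P)$ is graded. Let $f\in Z(\mathcal P)$ be homogeneous of degree $n$. We claim that there is an element $D_f\in\mathcal D_\hbar$ of degree $n$, lifting $f$, with

$$[D_f]=f(\xi)\quad\text{in }N_\xi. \tag{8.1}$$

Start with any homogeneous lift $D$. By Lemma 2.1c, the scalar $f(\xi)$ is killed by $\mathfrak d$. So the element $f-f(\xi)$ of $O_\xi$ is zero by Proposition 5.1b. This is (6.1) for $m=1$.

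Now assume (6.1) for some $m$. By Theorem 7.1, $b\in\mathcal P$. Both $\beta_\xi$ and the image of $b$ in $O_\xi$ are killed by $\mathfrak d$, and they have the same value at $\xi$. By Proposition 5.1b they are equal. Let $\tilde b\in\mathcal D_\hbar$ be a lift of $b$ of degree $n-m$. Then $D-\hbar^m\tilde b$ satisfies (6.1) for $m+1$. For $m>n$ we have $b=0$ by (6.2), so $D$ no longer changes. This proves the claim.

Equation (8.1) determines $D_f$, and we extend the definition linearly. Right multiplication by $U_\hbar^K$ preserves the left ideal $I(\xi)+\widehat U\mathfrak k$. Therefore

$$[D_fD]=f(\xi)[D]=[DD_f]\qquad\text{for all }D\in\mathcal D_\hbar.$$

By injectivity, $D_f$ is central and $D_fD_{f'}=D_{ff'}$.

Putting $\hbar=1$ gives a homomorphism $Z(\mathcal P)\to Z(\mathcal D)$ which preserves principal symbols. In particular it is injective. The principal symbol of a central operator is Poisson central, so surjectivity follows by induction on the order. The last assertion follows from (8.1) and the naturality of $I(\xi)$. ∎

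**8.2. Corollary.** *If $(G,K_0)$ is a Gelfand pair, then $\mathcal D\cong\mathcal P$ as filtered algebras.*

*Proof:* In this case $\mathcal D$ is commutative. So the bracket on $\mathcal P$ vanishes, and both algebras equal their centers. ∎

**Remark:** Conversely, if the bracket on $\mathcal P$ vanishes, then Theorem 8.1 gives $\operatorname{gr}Z(\mathcal D)=\mathcal P$. So $\mathcal D$ is commutative. This recovers a theorem of Rybnikov [Ry1].

## 9. Example: the Heisenberg group

Let $U=\mathbb C^n$ with $n\ge2$, and let $K=SL_n$. Put

$$\mathfrak g=sl_n\ltimes(U\oplus U^*\oplus\mathbb Cz),\qquad[u_i,u_j^*]=\delta_{ij}z.$$

*Section 2:* A point of $V$ is a triple $(a,a',\zeta)\in U^*\times U\times\mathbb C$. We have $\mathcal P=\mathbb C[t,\zeta]$ with $t=\langle a,a'\rangle$. The bracket is zero.

*Section 4:* A generic point falls under Case B, with $\mathfrak g'\cong sl_n\oplus Fz$. The induced covector on $sl_n$ is, up to sign, the traceless part of $a'\otimes a/\zeta$. Then Case C offers two parabolic subalgebras: the stabilizer of the line through $a'$, and the stabilizer of the hyperplane $\ker a$.

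*Section 7:* For $n\ge3$, the general orbit in the divisor $t=0$ has dimension $r=2n-1$, and Step 1 suffices. For $n=2$ it has dimension $2$, while $r=3$. In that case take the stabilizer of $\ker a$, replace $a$ by $\varepsilon a$, and keep $a'$ fixed. The stabilizer in $sl_2$ of the limit $(0,a',\zeta)$ is spanned by a nilpotent matrix killing $a'$. This matrix does not preserve $\ker a$. So (6.3) holds for this degeneration, whose center has codimension two in $V$.

*Section 8:* Use the dilations of the Heisenberg algebra, and the automorphism which exchanges $U$ with $U^*$ and $z$ with $-z$. Equivariance under them forces

$$D_\zeta=z,\qquad D_t=\tfrac12\sum_i(u_iu_i^*+u_i^*u_i).$$

Under $z\mapsto1$, $u_i\mapsto\partial/\partial x_i$, $u_i^*\mapsto x_i$, the second operator becomes

$$\sum_ix_i\frac{\partial}{\partial x_i}+\frac n2.$$

It changes sign under transposition. The constant $n/2$ is the shift $\rho$ of [Kn2] §10.
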